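# Measurable fields are pseudofinite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an infinite field is pseudofinite if and only if its definable sets obey double counting: whenever two definable maps between the same nonempty sets are $k$-to-one and $l$-to-one, $k=l$. It follows that every infinite field that is measurable in the sense of Macpherson and Steinhorn is pseudofinite. The same holds for generalised measurable fields, which answers a question of Anscombe, Macpherson, Steinhorn and Wolf, and for fields with a strong ordered Euler characteristic. We also deduce that the residue field at a nonstandard prime of a model of $I\Delta_0+\Omega_1$ is pseudofinite. The main step derives the leading term of the Lang–Weil estimate for curves from double counting, in every characteristic.

## 1. Introduction

### The problem

A field is *pseudofinite* if it is an infinite model of the theory of finite fields. Ax [2] proved that $K$ is pseudofinite exactly when the following three conditions hold:

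- $K$ is perfect;
- its absolute Galois group is $\widehat{\mathbb Z}$;
- it is *pseudo-algebraically closed* (PAC), meaning that every geometrically integral $K$-variety has a $K$-point.

Chatzidakis, van den Dries and Macintyre [3] used the Lang–Weil estimates to assign a dimension and a measure to each definable set in a pseudofinite field. Their theorem is the model for asymptotic classes and measurable structures [6, 16], for the conditions on pseudofinite dimension studied by García, Macpherson and Steinhorn [8], and for generalised measurable structures [1].

Recall that a structure is *MS-measurable* [16] if each nonempty definable set $X$ is assigned a pair $(\dim X,\operatorname{meas}X)\in\mathbb N\times\mathbb R_{>0}$ subject to these rules.

- A finite set $X$ receives $(0,|X|)$.
- In a definable family the pair takes finitely many values and varies definably.
- Measures add over disjoint unions, with pieces of lower dimension ignored.
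- (Fubini) If all fibres of a definable map $X\to Y$ receive $(d,\mu)$, then $X$ receives $(d+\dim Y,\ \mu\operatorname{meas}Y)$.

A basic question in this subject is whether the counting axioms characterise the fields from which they came. **Is every measurable field pseudofinite?** See [6, 16]. In its more general form it is Question 7.0.11 of [1]: *must generalised measurable fields be PAC?*

### Previous results

A counting argument of Scanlon gives the first two of Ax's conditions, both for fields with a strong ordered Euler characteristic and for MS-measurable fields; see [14] and [16, §5]. The PAC condition has remained open.

MS-measurable fields are supersimple, so the question is also a case of the conjecture that infinite supersimple fields are PAC. Such fields are perfect and bounded (Pillay–Poizat [21]) and have trivial Brauer group (Pillay–Scanlon–Wagner [22]). Generic rational points are known to exist on elliptic and hyperelliptic curves with generic moduli (Martin-Pizarro–Pillay [17]). They also exist on all elliptic curves when the field has a unique quadratic extension (Martin-Pizarro–Wagner [18]).

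There is a parallel gap in weak arithmetic. Macintyre [15] showed that residue fields at nonstandard primes in models of Peano arithmetic are pseudofinite. For the bounded arithmetic $I\Delta_0+\Omega_1$, D'Aquino and Macintyre [4] obtained the Galois-theoretic condition. To my knowledge, PAC was not known there either.

### New results

A structure is *unimodular* if, whenever $f,g:X\to Y$ are definable maps between nonempty definable sets, with all fibres of $f$ of finite size $k$ and all fibres of $g$ of finite size $l$, we have $k=l$. The notion originates in [11]; this version is called *functional unimodularity* in [1] (see also [12]).

Call a definable relation $R\subseteq K^n\times K^n$ *paradoxical* if there are integers $B>b\ge1$ such that

$$b+1\le|\{y:(x,y)\in R\}|\le B\quad\text{for all }x,\qquad |\{x:(x,y)\in R\}|\le b\quad\text{for all }y.$$

We call these sets the *rows* and *columns* of $R$.

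**Theorem A.** *For an infinite field $K$, in the language of rings, the following are equivalent.*

1. *$K$ is pseudofinite.*
2. *$K$ is unimodular.*
3. *$K$ has no paradoxical relation.*
4. *$K$ carries a multiplicative invariant mean (Definition 2.1).*

Thus the field axioms, together with either of the double counting schemes (2) and (3), axiomatise the theory of finite fields. No simplicity, rank or definability of measure is assumed.

**Corollary B.** *Let $K$ be an infinite field definable in a structure $M$. Then $K$, as a pure field, is pseudofinite in each of these cases:*

1. *$M$ is MS-measurable;*
2. *$M$ is generalised measurable;*
3. *$M$ has a nontrivial strong ordered Euler characteristic.*

*In case (1) the measure is determined as well. Suppose that $K$ receives the pair $(e,m)$. Then a nonempty set definable in the pure field, with Chatzidakis–van den Dries–Macintyre invariants $(d,\mu)$, receives $(de,\mu m^d)$.*

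**Corollary C.** *If $M\models I\Delta_0+\Omega_1$ and $p\in M$ is a nonstandard prime, then $M/pM$ is pseudofinite. Consequently, a sentence in the language of rings holds in every field $\mathbb F_p$ if and only if $I\Delta_0+\Omega_1$ proves that it holds modulo every prime.*

The conjecture for arbitrary supersimple fields is not settled here.

### Method

Section 2 constructs an integral from double counting, in the spirit of Tarski's theorem on paradoxical decompositions. Section 3 runs Scanlon's argument with this integral. The rest of the proof has three steps.

1. A ramified quadratic character on a curve integrates to zero over effective divisors of a suitable degree, because a definable bijection reverses its sign (§4).
2. Applying this to fibre products gives infinitely many orthogonal functions, all with the same correlation with the set of totally split divisors. This forces the character to integrate to zero over rational points (§5).
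3. Sign characters of Young subgroups of $S_n$ then show that every curve has measure one (§6).

Step 1 is a bijective form of the classical proof that a ramified $L$-function is a polynomial. The idea in step 2 of amplifying a character sum by fractional linear substitutions and a mean square is inspired by Davenport's estimates for character sums on the line [5], which predate Weil's theorem.

**Conventions.** Until §7, $K$ is an infinite field, and "definable" means definable with parameters in the language of rings. Bounded integer indices are coded by distinct elements of $K$. A *curve* is a smooth, projective, geometrically integral curve over $K$.

## 2. From double counting to a mean

A *simple function* on a definable set is a real-valued function with finitely many values and definable level sets. Let $\mathcal A_n$ be the space of simple functions on $K^n$. Appending dummy variables gives inclusions $\mathcal A_n\subseteq\mathcal A_{n+1}$. Put $\mathcal A=\bigcup_n\mathcal A_n$. For $g\in\mathcal A_m$ and $f\in\mathcal A_n$, write $(g\otimes f)(z,x)=g(z)f(x)$.

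A *kernel* on $K^n$ is a simple function $w$ on $K^n\times K^n$ whose support has rows and columns of bounded finite size. Its *divergence* is the simple function

$$\partial w(x)=\sum_y w(x,y)-\sum_y w(y,x).$$

**Definition 2.1.** An *invariant mean* is a positive linear functional $I:\mathcal A\to\mathbb R$ with $I(1)=1$ and $I(\partial w)=0$ for every kernel $w$. It is *multiplicative* if $I(g\otimes f)=I(g)I(f)$ for all $f$ and $g$.

We now prove the first three implications of Theorem A.

**Proof of (1)⇒(2).** For given formulas and given $k\ne l$, the absence of a counterexample is a first-order statement. It is true in every finite field. ∎

**Proof of (2)⇒(3).** Suppose that $R$ is paradoxical, with row sizes $r(x)$ and column sizes $c(x)$. Choose a rational $\lambda$ with $1<\lambda<(b+1)/b$. Put

$$\delta(x)=\frac{r(x)-\lambda c(x)}{\lambda-1}>0,\qquad w(x,y)=1_R(x,y)+\delta(x)1_{x=y}.$$

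Then $r+\delta=\lambda(c+\delta)$. Multiply $w$ by a positive integer so that it is integer-valued, and put $e(x)=\sum_yw(y,x)$. We have $e(x)\ge1$ and $\sum_yw(x,y)=\lambda e(x)$.

Choose a positive integer $N$ divisible by all the finitely many products $e(x)e(y)$. Define

$$Y=\{(x,i):x\in K^n,\ 1\le i\le e(x)\},$$

$$X=\Big\{\big((x,i),(y,j),k\big):(x,i),(y,j)\in Y,\ \ 1\le k\le \frac{N\,w(x,y)}{e(x)e(y)}\Big\}.$$

The fibre of the first projection $X\to Y$ over $(x,i)$ has size $N\sum_yw(x,y)/e(x)=\lambda N$. The fibre of the second projection over $(y,j)$ has size $N\sum_xw(x,y)/e(y)=N$. So $K$ is not unimodular. ∎

**Proof of (3)⇒(4).** A kernel $w$ on $K^n$ has the same divergence in $\mathcal A$ as the kernel $w(x,y)1_{s=t}$ on $K^{n+1}$. Hence the divergences form a linear subspace $\mathcal N\subseteq\mathcal A$.

We claim that no divergence is everywhere positive. Suppose that $\partial w>0$. Since $\partial w$ takes finitely many values and the rows and columns are bounded, we may perturb the nonzero values of $w$ to rationals and keep $\partial w>0$. After scaling, $w$ is integer-valued and $\partial w\ge1$.

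Replacing $w(x,y)$ by $w^+(x,y)+w^-(y,x)$ makes $w$ nonnegative without changing $\partial w$. Adding a kernel supported on the diagonal makes all column sums equal to one integer $b\ge1$. All row sums are then at least $b+1$. Choose distinct $t_1,t_2,\ldots\in K$. The relation

$$\big\{\big((x,s),(y,s+t_k)\big):s\in K,\ 1\le k\le w(x,y)\big\}$$

on $K^{n+1}$ is paradoxical. This contradiction proves the claim.

Since $\mathcal N=-\mathcal N$, every $f\in\mathcal N$ has $\sup f\ge0$. By Hahn–Banach, the zero functional on $\mathcal N$ extends to a linear functional $I$ on $\mathcal A$ with $I(f)\le\sup f$. Then $\inf f\le I(f)\le\sup f$, so $I$ is an invariant mean.

The invariant means form a nonempty convex set, compact for pointwise convergence. By Krein–Milman we may choose $I$ to be an extreme point. If $\tau$ is a permutation of coordinates, the kernel $f(x)1_{y=\tau x}$ shows that $I(f)=I(f\circ\tau^{-1})$. In particular, $I(1\otimes f)=I(f)$.

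Take $g\in\mathcal A_m$ with $1/3\le g\le2/3$, and put $I_g(f)=I(g\otimes f)/I(g)$. The function $g\otimes\partial w$ is the divergence of the kernel $g(z)1_{z=z'}w(x,y)$, so $I_g$ is an invariant mean. Moreover

$$I=I(g)\,I_g+I(1-g)\,I_{1-g}.$$

Extremality gives $I_g=I$. Such functions $g$ span $\mathcal A_m$, so $I$ is multiplicative. ∎

**In §§3–6 we fix a multiplicative invariant mean $I$ on $K$.**

## 3. Integration and the Galois group

Call a definable map *bounded* if its fibres have bounded finite size. For such a map $\varphi$ and a simple function $f$, put

$$\varphi_!f(y)=\sum_{\varphi(x)=y}f(x).$$

Call a definable set $X$ *$d$-bounded* if there is a bounded map $\varphi:X\to K^d$. For a simple function $f$ on such a set, define

$$\int_Xf\,d\mu_d=I(\varphi_!f),\qquad \mu_d(X)=\int_X1\,d\mu_d .$$

**Lemma 3.1.** *This integral is independent of $\varphi$. It is linear and positive, and $\mu_d(K^d)=1$. Moreover:*

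1. *If $\varphi:X\to Y$ is bounded and $Y$ is $d$-bounded, then $\int_Xf\,d\mu_d=\int_Y\varphi_!f\,d\mu_d$.*
2. *If $X$ is $d$-bounded and $Y$ is $e$-bounded, then $\int_{X\times Y}f\otimes g\,d\mu_{d+e}=\int_Xf\,d\mu_d\int_Yg\,d\mu_e$.*
3. *If $X$ is $(d-1)$-bounded, then $\mu_d(X)=0$.*

*Proof.* Given bounded maps $\varphi,\varphi':X\to K^d$, let $w(u,v)$ be the sum of $f(x)$ over those $x$ with $\varphi(x)=u$ and $\varphi'(x)=v$. This is a kernel with divergence $\varphi_!f-\varphi'_!f$, which proves independence. Linearity, positivity, the normalisation and (1) follow from the definition. Part (2) is multiplicativity.

For (3), the hyperplanes $K^{d-1}\times\{t\}$ are disjoint and have equal measure by (1). There are infinitely many of them, so they are null. The set $X$ has a bounded map to one of them, so it is null too. ∎

Positivity gives the Cauchy–Schwarz inequality in the usual way.

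If $V$ is a quasi-projective $K$-variety, we regard $V(K)$ as a definable set by partitioning $V$ into affine pieces. If $\dim V\le d$, then $V(K)$ is $d$-bounded, by Noether normalisation. By Lemma 3.1(3), subvarieties of dimension less than $d$ may be ignored when integrating against $\mu_d$.

The next proposition is Scanlon's argument, adapted to our setting.

**Proposition 3.2.** *$K$ is perfect and $\operatorname{Gal}(\overline K/K)\cong\widehat{\mathbb Z}$.*

*Proof.* Suppose that $K$ has characteristic $p>0$ and that $t\in K$ is not a $p$th power. Then $(x,y)\mapsto x^p+ty^p$ is injective. So $K^2$ is $1$-bounded, contradicting $\mu_2(K^2)=1$. Thus $K$ is perfect.

Identify the monic polynomials of degree $n$ with $K^n$, and let $c_n$ be the measure of the irreducible ones. The separable polynomials have measure one. By Lemma 3.1, the separable polynomials with exactly $m_i$ irreducible factors of degree $i$, for each $i$, have measure $\prod_i c_i^{m_i}/m_i!$. Summing over factorisation types gives the formal identity

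$$\exp\Big(\sum_{n\ge1}c_nT^n\Big)=\frac1{1-T}.$$

Hence $c_n=1/n$. In particular, $K$ has an extension of each degree.

Let $L/K$ have degree $n$, and identify $L$ with $K^n$. The generators of $L$ form the complement of finitely many proper subspaces, so they have measure one. Taking minimal polynomials is $|\operatorname{Aut}(L/K)|$-to-one on generators. Thus the irreducible polynomials with root field isomorphic to $L$ have measure $1/|\operatorname{Aut}(L/K)|\ge1/n$.

Nonisomorphic extensions give disjoint sets of polynomials. Since $c_n=1/n$, the extension $L$ is Galois and is the only extension of degree $n$ in $\overline K$. Every finite Galois group over $K$ therefore has at most one subgroup of each order, and so is cyclic. The result follows. ∎

Fix a topological generator $\sigma$ of $\operatorname{Gal}(\overline K/K)$, and let $K_n$ be the extension of degree $n$. After choosing a basis, the field $K_n$ and the action of $\sigma$ on it are definable in $K$.

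Since $K$ has exactly one quadratic extension, it has a nontrivial *quadratic character* $\chi$ with values in $\{\pm1\}$:

- If $\operatorname{char}K\ne2$, then $\chi$ is the character of $K^\times$ whose kernel is the group of squares. We write $u*v=uv$.
- If $\operatorname{char}K=2$, then $\chi$ is the character of $(K,+)$ with kernel $\{z^2+z:z\in K\}$. We write $u*v=u+v$.

**Lemma 3.3.** *Let $L/K$ be finite. Then $\chi\circ N_{L/K}$ is nontrivial if $\operatorname{char}K\neq2$, and $\chi\circ\operatorname{Tr}_{L/K}$ is nontrivial if $\operatorname{char}K=2$.*

*Proof.* The trace is surjective, which settles the second case. In the first case, let $L=K_n$, choose a nonsquare $u\in L$, and let $y^2=u$. Then $\sigma^ny=-y$. The element $z=\prod_{i=0}^{n-1}\sigma^iy$ satisfies $z^2=N_{L/K}(u)$ and $\sigma z=-z$. So this norm is a nonsquare in $K$. ∎

## 4. A sign-reversing bijection on divisors

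Let $Z$ be a curve of genus $g$. Its symmetric power $Z^{(h)}$ is a geometrically integral projective variety of dimension $h$. The $K$-points of $Z^{(h)}$ are the effective divisors of degree $h$ on $Z$ [19, §3]. We also view divisors as $\sigma$-invariant formal sums of points of $Z(\overline K)$.

Call $a\in K(Z)^\times$ *odd* if there is a closed point $P_0$ such that $v_{P_0}(a)$ is odd and, in characteristic $2$, also negative. Let $S$ be the set of zeros and poles of $a$, and let $\deg a$ be the degree of its polar divisor. Put

$$\mathfrak m=\sum_{P\in S}2|v_P(a)|\,P,\qquad \mathcal O_{\mathfrak m}=\prod_{P\in S}\mathcal O_{Z,P}\big/\mathfrak p_P^{\,2|v_P(a)|},$$

where $\mathfrak p_P$ is the maximal ideal at $P$. Thus $\dim_K\mathcal O_{\mathfrak m}=\deg\mathfrak m=4\deg a$.

For a divisor $D=\sum n_z z$ with support disjoint from $S$, put

$$a(D)=\begin{cases}\prod_z a(z)^{n_z}&\text{if }\operatorname{char}K\ne2,\\ \sum_z n_z\,a(z)&\text{if }\operatorname{char}K=2,\end{cases}\qquad\quad \psi_a(D)=\chi(a(D)).$$

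Here $a(D)\in K$ by Galois invariance, and $\psi_a(D+D')=\psi_a(D)\psi_a(D')$. For an effective divisor $D$ meeting $S$, put $\psi_a(D)=0$. The map $D\mapsto a(D)$ is a regular function on the open subset of $Z^{(h)}$ consisting of divisors that avoid $S$. Hence $\psi_a$ is a simple function on $Z^{(h)}(K)$.

**Lemma 4.1.** *If $a$ is odd, there is $u\in\mathcal O_{\mathfrak m}^\times$ with the following property. Whenever $f\in K(Z)$ is regular along $S$ and has image $u$ in $\mathcal O_{\mathfrak m}$, we have $\psi_a(\operatorname{div}f)=-1$.*

*Proof.* Suppose first that $\operatorname{char}K\ne2$. Weil reciprocity [23, Ch. III] states that $a(\operatorname{div}f)=f(\operatorname{div}a)$ when the two divisors have disjoint supports. Thus

$$a(\operatorname{div}f)=\prod_{P\in S}N_{K(P)/K}(f(P))^{v_P(a)}.$$

Take $u=1$ at every $P\ne P_0$. By Lemma 3.3, we can choose $u$ at $P_0$ so that its residue has nonsquare norm. Since $v_{P_0}(a)$ is odd, this $u$ works.

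Now suppose that $\operatorname{char}K=2$. The residues of the differential $a\,df/f$ sum to zero [23, Ch. II]. Its residue at a geometric point $z$ outside $S$ is $v_z(f)a(z)$. Hence $a(\operatorname{div}f)$ is the sum of its residues at the geometric points of $S$.

If $P\in S$ and $f_1\equiv1$ modulo $\mathfrak p_P^{2m}$, where $m=|v_P(a)|$, then $df_1/f_1$ vanishes at $P$ to order at least $2m-1\ge m$. So $a\,df_1/f_1$ is regular at $P$. Therefore the residues along $S$ depend only on the image of $f$ in $\mathcal O_{\mathfrak m}^\times$.

Let $t$ be a uniformiser at $P_0$. Write $a=\alpha t^{-n}$, where $n$ is odd and positive and $\alpha$ is a unit at $P_0$. Take $u=1$ at every $P\ne P_0$, and $u=1+\beta t^n$ at $P_0$, with $\beta\in\mathcal O_{Z,P_0}$. The residue at a geometric point $z$ above $P_0$ is $n\alpha(z)\beta(z)=\alpha(z)\beta(z)$. So

$$a(\operatorname{div}f)=\operatorname{Tr}_{K(P_0)/K}\big(\alpha(P_0)\beta(P_0)\big).$$

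By Lemma 3.3, we can choose $\beta$ so that $\chi$ takes the value $-1$ on this element. ∎

**Proposition 4.2.** *Let $a$ be odd, and put $h=4\deg a+g-1$. Then*

$$\int_{Z^{(h)}(K)}\psi_a\,d\mu_h=0.$$

*Proof.* Write $L(D)$ for the Riemann–Roch space of $D$. Let $\Omega$ be the set of $D\in Z^{(h)}(K)$ that avoid $S$ and satisfy $L(D-\mathfrak m)=0$.

*The complement of $\Omega$ is null.* Both conditions define open subsets of $Z^{(h)}$, the second by semicontinuity. The first is clearly nonempty. For the second, note that over $\overline K$ there is a non-effective divisor class of degree $g-1$, since the effective classes form a proper subset of the $g$-dimensional variety $\operatorname{Pic}^{g-1}$. Adding $\mathfrak m$ gives a class of degree $h\ge g$, which is effective by Riemann–Roch. So the second open set is also nonempty. As $Z^{(h)}$ is geometrically irreducible, the complement of their intersection has dimension less than $h$.

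*The bijection.* For $D\in\Omega$, the reduction map $L(D)\to\mathcal O_{\mathfrak m}$ has kernel $L(D-\mathfrak m)=0$. Also $\dim L(D)\ge h+1-g=\deg\mathfrak m$. So the reduction map is an isomorphism.

For $u\in\mathcal O_{\mathfrak m}^\times$, let $f\in L(D)$ be the unique function with image $u$, and put

$$T_u(D)=D+\operatorname{div}f.$$

This divisor is effective, avoids $S$, and is linearly equivalent to $D$. Hence it lies in $\Omega$. The function $1/f$ belongs to $L(T_uD)$ and has image $u^{-1}$. Thus $T_u$ is a bijection of $\Omega$ with inverse $T_{u^{-1}}$.

*Definability.* Fix a line bundle $\mathcal L$ on $Z$ of degree at least $h+g$, and a lift $\tilde u\in K(Z)$ of $u$. For each $D$, some nonzero section $s_0$ of $\mathcal L$ vanishes on $D$. Each $f\in L(D)$ then has the form $s_1/s_0$ with $s_1\in H^0(Z,\mathcal L)$. So, for $D,D'\in\Omega$, we have $D'=T_u(D)$ exactly when there are nonzero $s_0,s_1\in H^0(Z,\mathcal L)$ with

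$$D+\operatorname{div}s_1=D'+\operatorname{div}s_0$$

and

$$v_P(s_1-\tilde us_0)\ge v_P(s_0)+2|v_P(a)|\qquad(P\in S).$$

The first condition is algebraic. The second is a finite Boolean combination of linear conditions, because $v_P(s_0)\le\deg\mathcal L$. Hence $T_u$ is definable.

Finally, choose $u$ as in Lemma 4.1. Then $\psi_a\circ T_u=-\psi_a$ on $\Omega$. By Lemma 3.1(1), the integral equals its own negative. ∎

## 5. Cancellation on rational points

We now pass from divisors of large degree to points. This is the central step.

**Theorem 5.1.** *If $W$ is a curve and $a\in K(W)$ is odd, then*

$$\int_{W(K)}\psi_a\,d\mu_1=0.$$

*Proof.* Denote the integral by $A$. Choose a separable morphism $\pi:W\to\mathbb P^1$ over $K$, of degree $d$. Let $B\subset\mathbb P^1(\overline K)$ be the finite set consisting of the branch points of $\pi$ and the images of the zeros and poles of $a$.

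Since $K$ is infinite, $\mathrm{PGL}_2(K)$ is Zariski dense in $\mathrm{PGL}_2$. We can therefore choose $\gamma_1,\gamma_2,\ldots\in\mathrm{PGL}_2(K)$ inductively so that the sets $\gamma_iB$ are pairwise disjoint. Put $\pi_i=\gamma_i\circ\pi$.

**Step 1: fibre products.** For $i\ne j$, form the fibre product

$$Z_{ij}=\{(x,y)\in W\times W:\pi_i(x)=\pi_j(y)\}.$$

Its projections $p_1,p_2$ to $W$ are finite of degree $d$. The branch loci of $\pi_i$ and $\pi_j$ are disjoint, so at each point of $Z_{ij}$ at least one projection is étale. Hence $Z_{ij}$ is smooth.

Moreover, $Z_{ij}$ is the pullback of the diagonal of $\mathbb P^1\times\mathbb P^1$ under a finite morphism. It is therefore an ample divisor on $W\times W$, and so is geometrically connected [10, III.7.9]. Thus $Z_{ij}$ is a curve.

Numerically, $Z_{ij}$ is $d$ times the sum of a horizontal and a vertical fibre. By adjunction, its genus $g'$ satisfies

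$$2g'-2=2d^2+2d(2g_W-2),$$

where $g_W$ is the genus of $W$. In particular, $g'$ does not depend on $i$ and $j$.

Put $a_{ij}=(a\circ p_1)*(a\circ p_2)$. Suppose that $(x,y)\in Z_{ij}$ and that $x$ is a zero or pole of $a$. Then $\pi_j(y)\in\gamma_iB$, so $\pi_j(y)\notin\gamma_jB$. It follows that $p_1$ is étale at $(x,y)$ and that $a\circ p_2$ is a unit there. The symmetric statement also holds. Hence, in every characteristic, $a_{ij}$ is odd and $\deg a_{ij}=2d\deg a$.

Proposition 4.2 therefore applies to all the pairs $(Z_{ij},a_{ij})$ with the same integer $h=8d\deg a+g'-1$:

$$\int_{Z_{ij}^{(h)}(K)}\psi_{a_{ij}}\,d\mu_h=0\qquad(i\ne j).\tag{5.1}$$

**Step 2: orthogonal functions.** Let $X$ be the set of reduced effective divisors of degree $h$ on $\mathbb P^1$. It is the set of $K$-points of a dense open subset of $(\mathbb P^1)^{(h)}=\mathbb P^h$, so $\mu_h(X)=1$. Define simple functions on $X$ by

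$$F_i(E)=\sum_{\substack{D\in W^{(h)}(K)\\ \pi_{i*}D=E}}\psi_a(D).$$

View $E$ as a $\sigma$-stable set of $h$ geometric points. The divisors $D$ in this sum correspond to the $\sigma$-equivariant liftings $E\to W(\overline K)$ through $\pi_i$. In particular,

$$|F_i|\le d^h.\tag{5.2}$$

A pair of equivariant liftings, one through $\pi_i$ and one through $\pi_j$, is the same thing as an equivariant lifting to $Z_{ij}$. Suppose that $E$ avoids $\gamma_iB$, $\gamma_jB$ and the images of the zeros of $a_{ij}$. This excludes only a null subset of $X$. For a divisor $D$ on $Z_{ij}$ lifting $E$, we then have

$$a_{ij}(D)=a(p_{1*}D)*a(p_{2*}D).$$

Applying $\chi$ and summing, we find that $F_i(E)F_j(E)$ is the sum of $\psi_{a_{ij}}$ over the fibre above $E$ of the bounded map $Z_{ij}^{(h)}(K)\to\mathbb P^h(K)$. Lemma 3.1(1) and (5.1) give

$$\int_XF_iF_j\,d\mu_h=0\qquad(i\ne j).\tag{5.3}$$

**Step 3: split divisors.** Let $X_0\subseteq X$ consist of the sums of $h$ distinct $K$-rational points. An equivariant lifting of such a divisor consists of rational points of $W$. Each lifting arises from exactly $h!$ tuples $(x_1,\ldots,x_h)\in W(K)^h$ with distinct images under $\pi_i$. The tuples whose images are not distinct form a null set. Lemma 3.1 now gives, for every $i$,

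$$\int_{X_0}F_i\,d\mu_h=\frac1{h!}\int_{W(K)^h}\psi_a(x_1)\cdots\psi_a(x_h)\,d\mu_h=\frac{A^h}{h!}.$$

By Cauchy–Schwarz, (5.2) and (5.3), for every $N\geq 1$ we have

$$N\,\frac{|A|^h}{h!}=\Big|\int_{X_0}\sum_{i=1}^NF_i\,d\mu_h\Big|\le\Big(\int_X\Big(\sum_{i=1}^NF_i\Big)^2d\mu_h\Big)^{1/2}\le\sqrt N\,d^h.$$

The integers $d$ and $h$ do not depend on $N$. Letting $N\to\infty$ gives $A=0$. ∎

## 6. Every curve has measure one

We need a standard consequence of choosing a general pencil. We include a proof that covers characteristic $2$.

**Lemma 6.1.** *For every curve $C$ there are an integer $n\ge3$ and a curve $Y$ with a faithful action of $S_n$, defined over $K$, such that*

$$Y/S_n\cong\mathbb P^1,\qquad Y/S_{n-1}\cong C,$$

*and every transposition fixes a point of $Y(\overline K)$.*

*Proof.* Let $g$ be the genus of $C$. Choose a line bundle on $C$ of degree $n\ge2g+3$, and let $V$ be its space of sections. By Riemann–Roch, every effective divisor of degree at most $4$ over $\overline K$ imposes independent conditions on $V$.

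The sections vanishing on some divisor $3P$ therefore form a closed subset of $\mathbb P(V)$ of codimension at least $3-1=2$. Those vanishing on some divisor $2P+2Q$ form a closed subset of codimension at least $4-2=2$. A general pencil avoids both subsets and has no base point. Since $K$ is infinite, there is such a pencil over $K$.

This pencil defines a morphism $C\to\mathbb P^1$ of degree $n$. Each geometric fibre is reduced, or has exactly one double point and no other multiple point. Since $n\ge3$, every fibre has a simple point, so the morphism is separable.

Let $G^{\rm geo}\le G\le S_n$ be its geometric and arithmetic monodromy groups. Over $\overline K$, the orbit sizes of an inertia group are the ramification indices in the corresponding fibre. So each nontrivial inertia group is generated by a transposition.

The inertia groups generate $G^{\rm geo}$, because $\mathbb P^1_{\overline K}$ has no nontrivial connected finite étale cover [10, IV.2.5.3]. A transitive group generated by transpositions is the full symmetric group. Hence $G^{\rm geo}=G=S_n$.

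The Galois closure is therefore the function field of a geometrically integral curve $Y$. Some transposition lies in an inertia group, and all transpositions are conjugate. ∎

**Theorem 6.2.** *For every curve $C$, we have $\mu_1(C(K))=1$.*

*Proof.* Take $Y$ as in Lemma 6.1. Let $Y^\circ\subseteq Y(\overline K)$ be the cofinite set on which $S_n$ acts freely. The action commutes with $\sigma$. For $\tau\in S_n$, put

$$Y_\tau=\{y\in Y^\circ:\sigma y=\tau y\}.$$

This is a definable subset of $Y(K_{n!})$, and it has a bounded map to $\mathbb P^1(K)$. Put $\nu(\tau)=\mu_1(Y_\tau)$. Since $\rho Y_\tau=Y_{\rho\tau\rho^{-1}}$, the function $\nu$ is constant on conjugacy classes.

Let $H\le S_n$. A point $y\in Y^\circ$ has a $K$-rational image in $Y/H$ exactly when $y\in Y_\rho$ for some $\rho\in H$, and this $\rho$ is unique. So $\bigsqcup_{\rho\in H}Y_\rho$ maps $|H|$-to-one onto a cofinite subset of $(Y/H)(K)$. Therefore

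$$\mu_1\big((Y/H)(K)\big)=\frac1{|H|}\sum_{\rho\in H}\nu(\rho).\tag{6.1}$$

Suppose now that $H$ contains a transposition. Put $H^+=H\cap A_n$ and $W=Y/H$. The separable double cover $Y/H^+\to W$ is ramified, because that transposition fixes a point of $Y$.

This cover is given by an equation $z^2=a$, or $z^2+z=a$ in characteristic $2$, with $a\in K(W)$ odd. In characteristic different from $2$, this is immediate from ramification. In characteristic $2$, fix a branch point $P$ of the cover. Its residue field is perfect, so a leading polar term of even order at $P$ can be removed by adding an element $f^2+f$ to $a$. This process must end with a pole of odd order, since the cover would be unramified at $P$ if $a$ were regular there.

For all but finitely many $x\in W(K)$, the value $\psi_a(x)$ is $1$ if the two points of $Y/H^+$ above $x$ are rational, and $-1$ otherwise. If $x$ is the image of a point of $Y_\rho$, this says that $\psi_a(x)=\operatorname{sgn}\rho$. Theorem 5.1 gives $\sum_{\rho\in H}\operatorname{sgn}(\rho)\nu(\rho)=0$. Since also $\sum_{\rho\in H}\operatorname{sgn}\rho=0$, we obtain

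$$\sum_{\rho\in H}\operatorname{sgn}(\rho)\big(\nu(\rho)-\nu(1)\big)=0.\tag{6.2}$$

We prove that $\nu(\tau)=\nu(1)$ by downward induction on the number of cycles of $\tau$, counting fixed points as cycles. The case $\tau=1$ is trivial.

For $\tau\ne1$, let $H$ be the product of the symmetric groups on the cycles of $\tau$. It contains a transposition. Every element of $H$ either is conjugate to $\tau$ or has more cycles than $\tau$. By induction, elements of the second kind contribute zero to (6.2). Each element of the first kind contributes $\operatorname{sgn}(\tau)(\nu(\tau)-\nu(1))$. Hence $\nu(\tau)=\nu(1)$.

So $\nu$ is constant. Taking $H=S_n$ in (6.1) shows that the constant is $\mu_1(\mathbb P^1(K))=1$. Taking $H=S_{n-1}$ gives $\mu_1(C(K))=1$. ∎

**Proof of Theorem A, (4)⇒(1).** Finite sets are $\mu_1$-null, so by Theorem 6.2 every curve has infinitely many $K$-points. Since $K$ is perfect, every geometrically integral affine plane curve is birational to a smooth projective one, and therefore has a $K$-point. For an infinite field, this condition on plane curves implies PAC [7, Theorem 11.2.3]. Proposition 3.2 supplies the other two conditions in Ax's theorem. So $K$ is pseudofinite. ∎

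**Remark.** The proof of Theorem 6.2 uses no estimate for points over finite fields. On an infinite ultraproduct of finite fields, normalised counting is a multiplicative invariant mean. The argument therefore also proves that $|C(\mathbb F_q)|=(1+o(1))q$, uniformly for absolutely irreducible plane curves of bounded degree, without using Weil's theorem or Stepanov's method.

## 7. Applications

### Proof of Corollary B

If $M$ is unimodular, then so is every field definable in it. By Theorem A, it suffices to check that $M$ is unimodular. Suppose that definable maps $X\to Y$ are $k$-to-one and $l$-to-one, with $X$ and $Y$ nonempty.

1. If $M$ is MS-measurable, Fubini gives $k\operatorname{meas}Y=\operatorname{meas}X=l\operatorname{meas}Y$. Since $\operatorname{meas}Y>0$, we have $k=l$.
2. Generalised measurable structures are unimodular by [1, Theorem 6(ii)].
3. A nontrivial strong ordered Euler characteristic $\varepsilon$ takes values in a partially ordered ring with $0<1$ [14]. It is nonnegative and additive, gives points the value $1$, and satisfies the Fubini rule. Thus $(k-l)\varepsilon(Y)=0$ and $\varepsilon(Y)\ge1$, which forces $k=l$.

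It remains to identify the measure in case (1). Note that $e>0$, since $K$ has arbitrarily large finite subsets. For $X\subseteq K^n$ definable in the pure field, put

$$I(1_X)=\begin{cases}\operatorname{meas}(X)/m^n&\text{if }X\neq\emptyset\text{ and }\dim X=ne,\\0&\text{otherwise.}\end{cases}$$

Additivity and Fubini show that this extends to a multiplicative invariant mean. We now know that $K$ is pseudofinite. So the invariants of [3] make it MS-measurable, with $K$ receiving $(1,1)$, and they give a second such mean $I_0$.

We claim that $I$ and $I_0$ agree on definable sets $X\subseteq K$. By Kiefe's quantifier elimination for pseudofinite fields [13], $X$ is a Boolean combination of sets $\{x:\exists y\ F(x,y)=0\}$ with $0\neq F\in K[x,y]$. Outside a finite set of $x$, the number $N_F(x)$ of roots $y\in K$ is bounded. Hence $1_X$ agrees, outside a finite set, with a polynomial in finitely many functions $N_F$.

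A monomial in these functions counts the rational points in the fibres of a fibre product over the line. This fibre product is a $K$-variety of dimension at most one. By Theorem 6.2, each of its geometrically irreducible one-dimensional $K$-components has measure one under either mean. The other components, and the intersections of distinct components, have only finitely many $K$-points. This proves the claim.

Infinite definable subsets of $K$ have positive $I_0$-measure. So the claim gives the asserted formula for infinite subsets of $K$, and the formula is trivial for finite sets.

For $X\subseteq K^{n+1}$, project to $K^n$. Partition the image into finitely many sets, definable in the pure field, on which the fibres have constant invariants in the sense of [3]. The formula for $X$ follows by induction on $n$, using Fubini and additivity for both assignments. ∎

### Proof of Corollary C

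We use the weak pigeonhole principle of Paris, Wilkie and Woods [20]: in a model of $I\Delta_0+\Omega_1$, for $m>0$, there is no injection $[0,2m)\to[0,m)$ that is $\Delta_0$-definable with parameters.

The ring $K=M/pM$ is a field of characteristic zero. Identify it with the interval $[0,p)$ of $M$. Every relation definable in $K$ is then $\Delta_0$-definable in $M$. For standard $n$, base-$p$ notation identifies $K^n$ with the ordered set $[0,p^n)$.

Suppose that $K$ is not pseudofinite. By Theorem A it has a paradoxical relation, with column bound $b$. Choose a standard $k$ with $(b+1)^k\ge2b^k$, and put $c=b^k$. The $k$th Cartesian power of the relation is a definable relation $R$ on some $K^n$. Its rows are finite with at least $2c$ elements, and its columns have at most $c$ elements. Define

$$K^n\times\{1,\ldots,2c\}\longrightarrow K^n\times\{1,\ldots,c\},\qquad(x,i)\longmapsto(y,j),$$

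where $y$ is the $i$th element of the row of $x$, and $x$ is the $j$th element of the column of $y$.

The pair $(y,j)$ determines $x$, and then $i$, so this map is injective. It is $\Delta_0$-definable because $n$ and $c$ are standard. This contradicts the weak pigeonhole principle with $m=cp^n$. Hence $K$ is pseudofinite.

Finally, suppose that a sentence holds in every $\mathbb F_p$. By Ax [2], the pseudofinite fields of characteristic zero are exactly the infinite models of the theory of the fields $\mathbb F_p$. So the sentence holds in $M/pM$ for every model $M$ of $I\Delta_0+\Omega_1$ and every prime $p\in M$, standard or not. The completeness theorem gives the required proof in $I\Delta_0+\Omega_1$. The converse holds because $\mathbb N\models I\Delta_0+\Omega_1$. ∎

## References

1. S. Anscombe, D. Macpherson, C. Steinhorn, D. Wolf, *Multidimensional asymptotic classes*, arXiv:2408.00102.
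2. J. Ax, *The elementary theory of finite fields*, Ann. of Math. 88 (1968), 239–271.
3. Z. Chatzidakis, L. van den Dries, A. Macintyre, *Definable sets over finite fields*, J. Reine Angew. Math. 427 (1992), 107–135.
4. P. D'Aquino, A. Macintyre, *Non-standard finite fields over $I\Delta_0+\Omega_1$*, Israel J. Math. 117 (2000), 311–333.
5. H. Davenport, *On character sums in finite fields*, Acta Math. 71 (1939), 99–121.
6. R. Elwes, D. Macpherson, *A survey of asymptotic classes and measurable structures*, in Model Theory with Applications to Algebra and Analysis, Vol. 2, Cambridge University Press, 2008, 125–159.
7. M. Fried, M. Jarden, *Field Arithmetic*, 3rd ed., Springer, 2008.
8. D. García, D. Macpherson, C. Steinhorn, *Pseudofinite structures and simplicity*, J. Math. Log. 15 (2015).
9. I. Halupczok, *A measure for perfect PAC fields with pro-cyclic Galois group*, J. Algebra 310 (2007), 371–395. (Studies measures on fields already known to be PAC; compare the last assertion of Corollary B.)
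10. R. Hartshorne, *Algebraic Geometry*, Springer, 1977.
11. E. Hrushovski, *Unimodular minimal structures*, J. London Math. Soc. 46 (1992), 385–396.
12. C. Kestner, A. Pillay, *Remarks on unimodularity*, J. Symbolic Logic 76 (2011), 1453–1458.
13. C. Kiefe, *Sets definable over finite fields: their zeta-functions*, Trans. Amer. Math. Soc. 223 (1976), 45–59.
14. J. Krajíček, T. Scanlon, *Combinatorics with definable sets: Euler characteristics and Grothendieck rings*, Bull. Symbolic Logic 6 (2000), 311–330.
15. A. Macintyre, *Residue fields of models of P*, in Logic, Methodology and Philosophy of Science VI, North-Holland, 1982, 193–206.
16. D. Macpherson, C. Steinhorn, *One-dimensional asymptotic classes of finite structures*, Trans. Amer. Math. Soc. 360 (2008), 411–448.
17. A. Martin-Pizarro, A. Pillay, *Elliptic and hyperelliptic curves over supersimple fields*, J. London Math. Soc. 69 (2004), 1–13.
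18. A. Martin-Pizarro, F. Wagner, *Supersimplicity and quadratic extensions*, Arch. Math. Logic 48 (2009), 55–61.
19. J. S. Milne, *Jacobian varieties*, in Arithmetic Geometry, Springer, 1986, 167–212.
20. J. Paris, A. Wilkie, A. Woods, *Provability of the pigeonhole principle and the existence of infinitely many primes*, J. Symbolic Logic 53 (1988), 1235–1244.
21. A. Pillay, B. Poizat, *Corps et chirurgie*, J. Symbolic Logic 60 (1995), 528–533.
22. A. Pillay, T. Scanlon, F. Wagner, *Supersimple fields and division rings*, Math. Res. Lett. 5 (1998), 473–483.
23. J.-P. Serre, *Algebraic Groups and Class Fields*, Springer, 1988.
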